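\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Eq}{\mathscr{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trop}{trop}

\begin{document}

\title{Lagrangian geometry of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

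\begin{abstract}
We use flags resembling the biflags of Ardila, Denham, and Huh to study the relative equilibria of
$n$ point vortices in the plane. A continuous family of complex relative
equilibria produces a linear dependence among certain pairs of flats of the
complete graph. We deduce that, for every $n$, the number of relative equilibria
is finite unless the circulations lie in a subvariety of codimension at least
two. This settles the generic finiteness problem for point vortices. For six
vortices we prove finiteness for all positive circulations. We also compute the
generic number of complex relative equilibria, counted with multiplicity, as a
positive sum of beta invariants of matroids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Geometry of point vortices}

A system of \emph{point vortices} consists of distinct points $z_1,\ldots,z_n$
in the complex plane and nonzero real numbers $\Gamma_1,\ldots,\Gamma_n$, called
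\emph{circulations}. The conjugate of the velocity of the $k$-th vortex is
$\psi_k(z)/2\pi i$, where
\[
\psi_k(z)=\sum_{l\neq k}\frac{\Gamma_l}{z_k-z_l}.
\]
The configuration is a \emph{relative equilibrium} if it rotates rigidly.
Placing the center of rotation at the origin, this means that
$\psi(z)=\lambda\overline z$ for a nonzero real number $\lambda$. Relative
equilibria are counted up to translation, rotation, and scaling. Their study
goes back to Helmholtz, Kelvin, and J.~J.~Thomson; see \cite{ANSTV} for a survey.

If we set $w=\lambda\overline z$, the equation and its conjugate become
\begin{equation}\label{eq:vortex}
w=\psi(z)\quad\text{and}\quad z=\psi(w).
\end{equation}
Throughout the paper, we suppose that $n\geq 2$, allow $\Gamma$ to be any point
of $(\C^*)^n$, and regard $z$ and $w$ as independent vectors, each with distinct
coordinates. The equations are invariant under $(z,w)\mapsto(cz,c^{-1}w)$. We
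write $\Eq_\Gamma$ for the scheme of solutions with $z_1-z_2=1$, and call its
points the \emph{complex relative equilibria}. When $\Gamma$ is real, distinct
relative equilibria give distinct points of $\Eq_\Gamma$.

\subsection{Balanced pairs and their geometry}

Let $E$ be the set of two-element subsets of $[n]=\{1,\ldots,n\}$, and let $\M$
be the graphic matroid of the complete graph with edge set $E$. A \emph{flat} of
$\M$ is the set of edges lying within the blocks of a partition of $[n]$. For a
vector $x$ and an edge $e=\{k<l\}$, we write $x_e=x_k-x_l$ and
$u_e=\Gamma_k\Gamma_l$. For $S\subseteq[n]$ and $F\subseteq E$, we write $E(S)$
for the set of edges contained in $S$, and set
\[
\Gamma(S)=\sum_{k\in S}\Gamma_k,\qquad u(F)=\sum_{e\in F}u_e .
\]
We say that $\Gamma$ is \emph{non-neutral} if $\Gamma(S)\neq0$ for all nonempty
$S$. It is \emph{regular} if, in addition, $u(E(S))\neq0$ whenever $|S|\geq2$.
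Positive circulations are regular.

The \emph{conormal fan} of Ardila, Denham, and Huh \cite{ADH} is a subdivision
of the product of tropical linear spaces $\trop(\M)\times\trop(\M^\perp)$ that
is adapted to the addition map. Their idea is to draw a point of the product as
a configuration in a plane, with one point for each element of $E$, and to scan
the configuration along a line of slope $-1$. The scan produces a chain of pairs
of flats $F|G$, called a \emph{biflag}, in which one flat grows while the other
shrinks. The Lagrangian geometry of the conormal variety restricts the pairs
that can occur.

We use a similar scan on $\trop(\M)\times\trop(\M)$, which records the orders of
$z_e$ and $w_e$ along a degenerating solution of \eqref{eq:vortex}. The addition
map then records the orders of the squared distances $z_ew_e$. Equip $\C^n$ with
the bilinear form $\ip xy=\sum_k\Gamma_kx_ky_k$, and for flats $F$ and $G$ set
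\[
L_F=\{x\in\C^n \mid x_e=0\text{ for all } e\in F\},\qquad
V_{F|G}=L_F\cap L_G^\perp .
\]

\begin{definition}\label{def:balanced}
A pair of flats $F|G$ is \emph{balanced} for $\Gamma$ if
\begin{enumerate}[(1)]\itemsep 3pt
\item $u(F)+u(G)=u(E)$, and
\item there are $x\in V_{F|G}$ and $y\in V_{G|F}$ such that
$F=\{e\mid x_e=0\}$ and $G=\{e\mid y_e=0\}$.
\end{enumerate}
A balanced pair is \emph{resonant} if $x_ky_k\neq0$ for some $x\in V_{F|G}$,
some $y\in V_{G|F}$, and some $k$. The pairs $E|\varnothing$ and
$\varnothing|E$ are \emph{trivial}, and all other pairs are \emph{proper}.
\end{definition}

We write $\e_F$ for the indicator vector of $F$ in $\mathbb Z^E$, and set
$\varepsilon_{F|G}=\e_F+\e_G-\e_E$.

\begin{theorem}\label{thm:pairs}
If $\Gamma$ is non-neutral and $\Eq_\Gamma$ is infinite, then there is a
nonempty list of proper balanced pairs $F_1|G_1,\ldots,F_m|G_m$, possibly with
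repetitions, such that
\[
\varepsilon_{F_1|G_1}+\cdots+\varepsilon_{F_m|G_m}=0 .
\]
If $\Gamma$ is regular, the list can be chosen to contain a resonant pair.
\end{theorem}

For given $\Gamma$, the existence of such a list is a finite problem in linear
programming.

\subsection{Finiteness of relative equilibria}

The problem of Chazy, Wintner, and Smale asks whether $n$ gravitating bodies
have finitely many relative equilibria \cite{Smale}, \cite[Problem 9]{ACS}. Its
counterpart for vortices, studied in \cite{ON87,ON07,HM,DP,Yu,YZ}, has a generic
form and a positive form.

\begin{conjecture}\label{conj}
For every $n$, the number of relative equilibria of $n$ vortices is finite
\begin{enumerate}[(1)]\itemsep 3pt
\item for all circulations outside a proper algebraic subset, and
\item for all positive circulations.
\end{enumerate}
\end{conjecture}

Some hypothesis is needed: Roberts found a continuum of relative equilibria for
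the circulations $(1,1,1,1,-\frac12)$ \cite{Roberts}. We prove the first part of
the conjecture in a stronger form.

\begin{theorem}\label{thm:codim}
Conjecture \ref{conj}(1) holds. For every $n$, the set of $\Gamma$ for which
$\Eq_\Gamma$ is infinite is contained in a subvariety of $(\C^*)^n$ of
codimension at least two.
\end{theorem}

We also prove the next case of the second part.

\begin{theorem}\label{thm:six}
If $n\leq6$, then $\Eq_\Gamma$ is finite for all positive circulations.
\end{theorem}

We do not prove Conjecture \ref{conj}(2) for $n\geq7$. Remark \ref{rem:eight}
shows that Theorem \ref{thm:pairs} alone cannot prove it for all $n$.

\medskip
\noindent{\bf Previous work.}
For generic circulations and any $n$, O'Neil counted the configurations that are
at rest or translate rigidly, and bounded the number of collinear relative
equilibria \cite{ON87}. Finiteness for four vortices was proved by O'Neil
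\cite{ON07} and by Hampton and Moeckel \cite{HM} under explicit conditions on
the circulations, and by Yu \cite{Yu} in general. Yu and Zhu proved finiteness
for five vortices outside a subvariety of codimension two, and for five vortices
of the same sign \cite{YZ}. For six vortices, Dias and Pan proved generic
finiteness within a class of symmetric configurations \cite{DP}. To our
knowledge, both parts of Conjecture \ref{conj} were open for every $n\geq6$.

The strategy of following a complex curve of solutions to infinity is that of
\cite{HM} and of Albouy and Kaloshin \cite{AK}. The latter work in the variables
$z$ and $w$, and prove finiteness outside codimension two for five gravitating
bodies; the recent preprints \cite{Tomar,CT,LL} remove their exceptional set.
Jensen and Leykin phrase the strategy in terms of the balancing condition for
tropical curves \cite{JL}. Two copies of the Bergman fan of a graph are used to
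study planar distance equations in \cite{CDG}. What we add is
Proposition~\ref{prop:local}, which constrains the degenerations for all $n$ at
once and replaces the enumeration of diagrams or polyhedral cones.

\subsection{The degree of the vortex equations}

When there is no proper balanced pair, no solution is lost at infinity, and we
can count the solutions. Let $\mu(F)$ be the value $\mu(\varnothing,F)$ of the
M\"obius function of $\M$, so that $|\mu(F)|$ is the product of $(|S|-1)!$ over
the blocks $S$ of $F$. Let $\M_G$ be the matroid on $E$ represented by the linear
forms $x_e$ on $L_G^\perp$. We write $\beta$ for Crapo's beta invariant. For a
matroid without loops or coloops, it is the degree of the conormal fan with
respect to the addition map \cite[Theorem 1.2]{ADH}.

\begin{theorem}\label{thm:degree}
If $\Gamma$ is regular and has no proper balanced pair, then $\Eq_\Gamma$ is
finite of length $\sum_G|\mu(G)|\,\beta(\M_G)$. For general $\Gamma$, the
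hypothesis holds and the length is
\[
R_n=\sum_{F,G}\mu(F)\,\mu(G)\,\nu(F,G),
\]
where $\nu(F,G)$ is the largest size of a subset of $[n]$ that meets each block
of $F$ and each block of $G$ at most once. For every regular $\Gamma$, the scheme
$\Eq_\Gamma$ has at most $R_n$ isolated points, counted with multiplicity.
\end{theorem}

For $n=2,3,4,5,6$, the values of $R_n$ are
\[
1,\quad 5,\quad 56,\quad 1104,\quad 33384 .
\]
The number $56$ is the upper bound found by O'Neil \cite{ON07}. Together with
Theorem~\ref{thm:six}, the last value bounds the number of relative equilibria
of any six vortices of the same sign. We do not claim that the solutions are
simple for general $\Gamma$.

\section{The balanced pairs of a vortex system}

In this section we prove Theorem \ref{thm:pairs}. Roberts' continuum will serve
as the running example.

\subsection{Pairs of flats and their tables}

Given a pair of flats $F|G$, we call the blocks of $F$ \emph{rows}, the blocks
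of $G$ \emph{columns}, and their nonempty intersections \emph{cells}. An edge is
\emph{close} if its ends lie in the same cell, and \emph{far} if its ends lie in
different rows and different columns. The vector $\varepsilon_{F|G}$ is $1$ on
close edges, $-1$ on far edges, and $0$ elsewhere. Thus the first condition of
Definition \ref{def:balanced} says that the close edges and the far edges have
the same total weight:
\[
\varepsilon_{F|G}\cdot u=0 .
\]

\begin{lemma}\label{lem:far}
If neither $F$ nor $G$ is equal to $E$, then there is a far edge. In particular,
$\varepsilon_{F|G}=0$ if and only if $F|G$ is trivial.
\end{lemma}

\begin{proof}
If $F\neq E$, the edges outside $F$ form a connected spanning graph, and the
only flat containing them is $E$. For the second statement, note that
$\varepsilon_{F|G}=0$ exactly when $G$ is the complement of $F$.
\end{proof}

The \emph{table} of $F|G$ is the matrix $T=T_{F|G}$ with entries
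$T_{RS}=\Gamma(R\cap S)$, for rows $R$ and columns $S$. It is the matrix of the
pairing between $L_F$ and $L_G$ in the bases of indicator vectors of blocks. Its
left kernel is $V_{F|G}$ and its right kernel is $V_{G|F}$.

\subsection{The vortex equations as a conormal condition}

Grouping the terms by edges gives the identity
\begin{equation}\label{eq:pairing}
\ip{x}{\psi(z)}=\sum_{e\in E}u_e\frac{x_e}{z_e}\quad\text{for all $x$.}
\end{equation}
Let $\one$ be the vector of ones, and let $L=\one^\perp$. Taking $x=\one$ and
$x=z$, we see that every solution of \eqref{eq:vortex} satisfies
\begin{equation}\label{eq:virial}
z\in L,\qquad w\in L,\qquad \ip zw=u(E).
\end{equation}

\begin{remark}
Let $V\subseteq\C^E$ be the space of vectors $(x_e)$, which represents $\M$, and
suppose $\Gamma([n])\neq0$. For $w\in L$ we have
$\Gamma([n])\ip xw=\sum_eu_ex_ew_e$. Therefore $w=\psi(z)$ says that the vector
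with coordinates $y_e=u_e(1/z_e-w_e/\Gamma([n]))$ annihilates $V$. The products
$z_ey_e$ are symmetric in $z$ and $w$. So a relative equilibrium gives two points
of the conormal variety $V\times V^\perp$ in the same fiber of coordinatewise
multiplication, the map that tropicalizes to the addition map of \cite{ADH}.
\end{remark}

\subsection{The flag of a formal solution}

Throughout this subsection, $\Gamma$ is non-neutral. The orthogonal projection
$\pi_F$ onto $L_F$ is then defined: it replaces each coordinate of a vector by
the weighted mean over its block.

Let $K=\C(\!(t)\!)$, with its valuation $\val$. The valuation of a vector is the
least valuation of its coordinates, and $f\equiv g$ means $\val(f-g)>0$. For use
in Section~\ref{sec:degree}, we allow the weights in \eqref{eq:pairing} to move.

\begin{definition}
A \emph{formal solution} is a pair of vectors $z,w\in K^n$, each with distinct
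coordinates, such that
\begin{equation}\label{eq:formal}
\ip xw=\sum_ea_e\frac{x_e}{z_e}\quad\text{and}\quad
\ip zx=\sum_eb_e\frac{x_e}{w_e}\quad\text{for all $x\in K^n$},
\end{equation}
for some $a_e,b_e\in K$ with $a_e\equiv b_e\equiv u_e$.
\end{definition}

We scan the points $(\val z_e,\val w_e)$ from the position $(\theta,-\theta)$,
where $\theta\in\mathbb Z+\frac12$, and record the sets
\[
F_\theta=\{e\mid\val z_e>\theta\},\qquad G_\theta=\{e\mid\val w_e>-\theta\}.
\]
These are flats by the ultrametric inequality. As $\theta$ increases, $F_\theta$
shrinks and $G_\theta$ grows. In \cite[Section 2.4]{ADH} the scanning line lies
below the configuration, so that there are no far edges. Our line passes through
the configuration, and far edges are offset by close ones.

\begin{proposition}\label{prop:local}
Let $(z,w)$ be a formal solution, and let $F|G=F_\theta|G_\theta$.
\begin{enumerate}[(1)]\itemsep 3pt
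\item For each block $S$ of $F$, we have
$\sum_{k\in S}\Gamma_k(z-\pi_Fz)_k\,w_k\equiv u(E(S))$. The same holds with the
roles of $(z,F)$ and $(w,G)$ exchanged.
\item The pair $F|G$ is balanced.
\item If $\val z_k<\theta$ and $\val w_k<-\theta$ for some $k$, then $F|G$ is
resonant.
\end{enumerate}
\end{proposition}

\begin{proof}
Each coordinate of $z-\pi_Fz$ is a complex linear combination of the $z_e$ with
$e\in F$, and similarly for $w$. Hence
\begin{equation}\label{eq:small1}
\val(z-\pi_Fz)>\theta,\qquad \val(w-\pi_Gw)>-\theta .
\end{equation}
Let $x$ agree with $z-\pi_Fz$ on the block $S$ and vanish elsewhere. The ratio
$x_e/z_e$ is $1$ if $e$ is contained in $S$, and $0$ if $e$ is disjoint from $S$.
In the remaining case $e\notin F$, so $\val z_e<\theta$ and the ratio has positive
valuation. The first statement now follows from \eqref{eq:formal}. Summing over
the blocks, and also taking $x=z$ in \eqref{eq:formal}, we get
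\[
\ip{z-\pi_Fz}{w}\equiv u(F),\qquad
\ip{z}{w-\pi_Gw}\equiv u(G),\qquad \ip zw\equiv u(E).
\]
In terms of the self-adjoint operator $H=1-\pi_F-\pi_G$, this gives
\begin{equation}\label{eq:flux}
u(F)+u(G)-u(E)\equiv\ip{z}{Hw}.
\end{equation}

Next, let $x$ be the indicator vector of a block of $G$. Then $x_e=0$ for
$e\in G$, while $\val(1/w_e)>\theta$ for $e\notin G$. The second equation of
\eqref{eq:formal} gives $\val\ip zx>\theta$. Using this and the symmetric
argument, we obtain
\begin{equation}\label{eq:small2}
\val(\pi_Gz)>\theta,\qquad \val(\pi_Fw)>-\theta .
\end{equation}

Write $z=z^-+z^+$, where $z^-$ collects the terms of the Laurent series of $z$
with exponent less than $\theta$. Write $w=w^-+w^+$, where $w^-$ collects the
terms with exponent less than $-\theta$. The projections are constant matrices,
so they commute with truncation. Thus \eqref{eq:small1} and \eqref{eq:small2}
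say that
\[
z^-\in V_{F|G}\otimes\C[t,t^{-1}],\qquad w^-\in V_{G|F}\otimes\C[t,t^{-1}].
\]
The operator $H$ annihilates both $V_{F|G}$ and $V_{G|F}$, and therefore
\[
\ip z{Hw}=\ip{z^+}{Hw^+}\equiv0 .
\]
The left-hand side of \eqref{eq:flux} is a complex number, so it is zero.

Finally, $z^-_e=0$ if and only if $e\in F$, and $w^-_e=0$ if and only if
$e\in G$. Evaluating $z^-$ and $w^-$ at a general value of $t$ gives the vectors
$x$ and $y$ required by Definition~\ref{def:balanced}. Under the hypothesis of
the third statement, $z_k^-$ and $w_k^-$ are nonzero, and so $x_ky_k\neq0$.
\end{proof}

\begin{example}\label{ex:roberts}
For $\Gamma=(1,1,1,1,-\frac12)$, the equations \eqref{eq:vortex} have the
solutions
\[
z=(p,-p,q,-q,0),\qquad w=\frac{2}{p^2-q^2}\,(p,-p,-q,q,0).
\]
Take $p=1$, $q=1+t$, and $\theta=\frac12$. The rows are $13,24,5$ and the columns
are $14,23,5$. There are no close edges, and the far edges are those of $E(125)$
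and $E(345)$, of total weight zero. The vectors $(1,-1,1,-1,0)$ and
$(1,-1,-1,1,0)$ show that the pair is resonant.
\end{example}

\subsection{The balanced pairs of a curve}\label{ss:curve}

Suppose that $\Eq_\Gamma$ is infinite, and let $C$ be the smooth projective model
of an irreducible curve in it. The coordinates $z_k$ and $w_k$ are rational
functions on $C$. A solution of \eqref{eq:vortex} is determined by the
differences $z_e$, so some $z_e$ is nonconstant on $C$, while $z_{12}=1$.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Expanding in a local parameter at a point of $C$ gives a formal solution. List
the proper pairs $F_\theta|G_\theta$, for all points of $C$ and all $\theta$. They
are balanced by Proposition \ref{prop:local}. The list is finite, because the pair
is trivial when $|\theta|$ is large, and is trivial for all $\theta$ when every
$z_e$ and $w_e$ has valuation zero. The list is nonempty, because at a pole of
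$z_e$ the flat $F_{-1/2}$ contains $12$ but not $e$.

At any point of $C$, counting the half-integers between $-\val w_e$ and
$\val z_e$ gives
\[
\sum_\theta\big(\varepsilon_{F_\theta|G_\theta}\big)_e=\val(z_ew_e).
\]
The divisor of $z_ew_e$ has degree zero, and trivial pairs contribute nothing.
This proves the first statement.

Now suppose that $\Gamma$ is regular and that no pair in the list is resonant.
Trivial pairs are not resonant either, since $V_{E|\varnothing}=0$. If $z_kw_k$
had a pole, there would be a $\theta$ with $\val z_k<\theta<-\val w_k$, contrary
to Proposition \ref{prop:local}(3). Hence each $z_kw_k$ is constant on $C$. Let
$O$ be the set of $k$ for which the constant is zero. At most one $z_k$ and at most
one $w_k$ vanish identically, so $|O|\leq2$.

Let $F|G=F_\theta|G_\theta$ be any pair in the list, and partition $[n]$ into
\[
A=\{k\mid\val z_k<\theta\},\qquad B=\{k\mid\val w_k<-\theta\},\qquad
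Z=[n]-A-B .
\]
For $k\in Z$ we have $\val(z_kw_k)>0$, so $Z\subseteq O$. The set $B\cup Z$ is
empty or a block of $F$, and every other block $S$ lies in $A$. For such $S$, each
term of the sum in Proposition~\ref{prop:local}(1) has positive valuation, by
\eqref{eq:small1}. Thus $u(E(S))=0$, and $S$ is a singleton by regularity. The
same reasoning applies to $G$, so
\[
F=E(B\cup Z),\qquad G=E(A\cup Z),\qquad u(E(Z))=\Gamma(A)\,\Gamma(B),
\]
where the last equation expresses that the pair is balanced. If $|Z|\leq1$, then
$A$ or $B$ is empty and the pair is trivial. Therefore $Z=O$ has two elements, and
it is a close edge. This holds for every pair in the list, which contradicts the
first statement.
\end{proof}

\begin{example}
The curve of Example \ref{ex:roberts} has six proper pairs. The point $p=0$
contributes $\e_{E(125)}$ twice, the point $q=0$ contributes $\e_{E(345)}$ twice,
and each of the points $q=\pm p$ contributes $-\e_{E(125)}-\e_{E(345)}$.
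\end{example}

\section{Degree computations for the vortex equations}\label{sec:degree}

Throughout this section, $\Gamma$ is regular. For a subspace $W$ of $L$, we write
$\PP(W)^\circ$ for the part of $\PP(W)$ where all $x_e$ are nonzero.

\subsection{Relative equilibria as critical points}

Consider the variety
\[
U=\big\{([z],[w])\in\PP(L)^\circ\times\PP(L)^\circ \mid \ip zw\neq0\big\}.
\]
It is smooth and irreducible of dimension $2n-4$. The functions $z_e/z_{12}$ and
$w_e/w_{12}$ for $e\neq12$, together with $\ip zw/(z_{12}w_{12})$, embed $U$ as a
closed subvariety of a torus. The invariant one-forms on this torus restrict to
\[
\omega_{a,b}=\sum_ea_e\,d\log z_e+\sum_eb_e\,d\log w_e-\sigma\,d\log\ip zw,
\qquad \sigma=\sum_ea_e=\sum_eb_e .
\]
Let $\mathscr A$ be the vector space of such exponents $(a,b)$. When
$\sigma\neq0$, we represent each point of $U$ by the unique pair with $z_{12}=1$
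and $\ip zw=\sigma$. The vanishing of $\omega_{a,b}$ is then the system
\eqref{eq:formal} for $x\in L$, and that system holds automatically for $x=\one$.
By \eqref{eq:pairing} and \eqref{eq:virial}, the zero scheme of $\omega_{u,u}$ is
$\Eq_\Gamma$.

We use the following theorem of Huh \cite[Theorem 1]{Huh}; see also \cite{FK}. On
a smooth irreducible closed subvariety $U$ of a torus, a general invariant
one-form has exactly $(-1)^{\dim U}\chi(U)$ zeros. The exponents $(u,u)$ are far
from general, and the balanced pairs control whether this matters.

\begin{proposition}\label{prop:euler}
If $\Gamma$ has no proper balanced pair, then $\Eq_\Gamma$ is finite of length
$\chi(U)$.
\end{proposition}

\begin{proof}
Let $X\subseteq U\times\mathscr A$ be the zero scheme of the family
$\omega_{a,b}$. These forms span every cotangent space of $U$, so $X$ is a vector
bundle over $U$. It is smooth and irreducible, of the same dimension as
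$\mathscr A$.

We claim that the closure of $X$ in $\PP(L)\times\PP(L)\times\mathscr A$ has no
point outside $X$ lying over $(u,u)$. Any point of the closure over $(u,u)$ is the
limit of a $K$-point of $X$, which is a formal solution $(z,w)$. By
Proposition~\ref{prop:local} and the hypothesis, all its pairs
$F_\theta|G_\theta$ are trivial. Since $z_{12}=1$, it follows that
$\val z_e=\val w_e=0$ for all $e$. The forms $x_e$ span the dual of $L$, so $z$ and
$w$ have limits with distinct coordinates. Moreover $\ip zw=\sigma$ tends to
$u(E)\neq0$. Thus the limit lies in $U\times\mathscr A$, and hence in $X$.

Consequently $X\to\mathscr A$ is proper over a Zariski neighborhood of $(u,u)$.
Being affine, it is finite there. A finite map between smooth irreducible
varieties of the same dimension is flat. So the length of $\Eq_\Gamma$ is the
number of points in a general fiber, which is $\chi(U)$.
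\end{proof}

\subsection{The Euler characteristic and beta invariants}

\begin{proposition}\label{prop:beta}
We have
\[
\chi(U)=\sum_{F,G}\mu(F)\,\mu(G)\rk T_{F|G}=\sum_G|\mu(G)|\,\beta(\M_G).
\]
\end{proposition}

\begin{proof}
By M\"obius inversion, the indicator function of $\PP(L)^\circ$ is the sum over
$F$ of $\mu(F)$ times the indicator function of $\PP(L\cap L_F)$.

Given a bilinear form on $W\times W'$, consider the locus in
$\PP(W)\times\PP(W')$ where it is nonzero. This locus is a bundle of affine spaces
over the complement of the projectivized left kernel, so its Euler characteristic
is the rank of the form. On $(L\cap L_F)\times(L\cap L_G)$ our form has rank
$\rk T_{F|G}-1$, because $\one$ splits off orthogonally. Since
$\sum_F\mu(F)=0$, we obtain the first equality.

Now substitute $\rk T_{F|G}=\dim L_F-\dim V_{F|G}$. The first term disappears on
summing over $G$. The second is the Euler characteristic of
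$\PP(L_F\cap L_G^\perp)$. Applying M\"obius inversion again gives
\[
\chi(U)=-\sum_G\mu(G)\,\chi\big(\PP(L_G^\perp)^\circ\big).
\]
Let $r=\dim L_G^\perp$, which is the rank of $G$. The sign of $\mu(G)$ is
$(-1)^r$, and the arrangement complement $\PP(L_G^\perp)^\circ$ has Euler
characteristic $(-1)^{r-1}\beta(\M_G)$; see \cite{OT}. When $\M_G$ has a loop, the
complement is empty and $\beta(\M_G)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
The first statement follows from Propositions \ref{prop:euler} and
\ref{prop:beta}. For each proper pair, $\varepsilon_{F|G}\cdot u$ is a nonzero
polynomial in $\Gamma$ by Lemma \ref{lem:far}. Hence a general $\Gamma$ is regular
and has no proper balanced pair. The entries of a table at its cells are
independent linear forms in $\Gamma$, so the general rank of $T_{F|G}$ is
$\nu(F,G)$. This proves the second statement.

Near any regular $\Gamma$, the varieties $U$ form a smooth family and
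$\omega_{u,u}$ varies holomorphically. An isolated zero of multiplicity $m$
therefore deforms to nearby zeros of total multiplicity $m$. Comparing with a
nearby general $\Gamma$ gives the last statement.
\end{proof}

\begin{example}
For general $\Gamma$, the matroid $\M_G$ has a loop when $G$ has two singleton
blocks. The remaining terms for $n\leq6$, grouped by the block sizes of $G$, are
\[
\begin{array}{|c|l|l|}
\hline
n&\text{block sizes}&\sum|\mu(G)|\cdot\beta(\M_G)\\ \hline
3&3;\ \ 21&2\cdot1+3\cdot1=5\\
4&4;\ \ 31,22&6\cdot2+11\cdot4=56\\
5&5;\ \ 41,32;\ \ 221&24\cdot6+50\cdot18+15\cdot4=1104\\
6&6;\ \ 51,42,33;\ \ 321;\ \ 222&
120\cdot24+274\cdot96+120\cdot30+15\cdot40=33384\\ \hline
\end{array}
\]
The term $G=E$ and the identity $\sum_F|\mu(F)|=n!$ give the bounds
\[
(n-1)!\,(n-2)!\leq R_n\leq n\,(n!)^2 .
\]
\end{example}

\section{Finiteness of relative equilibria}

We say that a point $\Gamma$ of an irreducible variety $Y\subseteq(\C^*)^n$ is
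\emph{very general} if every integer polynomial that vanishes at $\Gamma$
vanishes on $Y$. Every nonempty Zariski open subset of $Y$ contains such a point.
To prove Theorem \ref{thm:codim}, we show that $\Eq_\Gamma$ is finite at a very
general point of any hypersurface.

\subsection{Resonance in codimension two}

\begin{proposition}\label{prop:resonance}
Let $\Gamma$ be a very general point of an irreducible hypersurface $Y$. If
$\Gamma$ is non-neutral, then it has no resonant pair.
\end{proposition}

\begin{proof}
Suppose that $F|G$ is resonant, with $x_ky_k\neq0$, and let $R$ and $S$ be the row
and the column of $k$. Since $x$ is in the left kernel of the table $T$, the
standard basis vector indexed by $R$ is not in the column space of $T$. Likewise,
the standard basis vector indexed by $S$ is not in the row space. Thus changing
$\Gamma_k$ increases the rank of $T$. It follows that some minor $D$ of $T$ is a
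nonzero polynomial that vanishes at $\Gamma$, and $Y$ is a component of the
hypersurface $D=0$.

Consider the torus that rescales the circulations in each row and in each column.
It multiplies $D$ by a character. Being connected, it preserves $Y$. The
polynomial $\varepsilon_{F|G}\cdot u$ vanishes on $Y$, and hence so does each of
its weight components. The components formed by far edges give
\begin{equation}\label{eq:permanent}
T_{RS}T_{R'S'}+T_{RS'}T_{R'S}=0\quad\text{for all $R\neq R'$ and $S\neq S'$.}
\end{equation}

The nonzero vectors $x$ and $y$ are orthogonal to $\one$, so they are not
constant, and neither $F$ nor $G$ is $E$. By Lemma \ref{lem:far} there is a far
edge. The entries of $T$ at cells are nonzero, so $T$ has a $2\times2$ submatrix
with nonzero diagonal entries. By \eqref{eq:permanent}, the determinant of this
submatrix is twice the product of those entries, and is nonzero.

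Applying \eqref{eq:permanent} to any further row, together with each of these two
rows, shows that it is zero in these two columns. Similarly, any further column is
zero in these two rows. One more application of \eqref{eq:permanent} shows that
all entries outside the submatrix are zero. But every row and every column
contains a cell. Hence $T$ is an invertible $2\times2$ matrix, contradicting
$x\neq0$.
\end{proof}

\subsection{The irregular hypersurfaces}

It remains to treat the hypersurfaces on which regularity fails. These are the
quadrics $u(E(S))=0$ for $|S|\geq3$, which are irreducible because they have rank
$|S|$, and the hyperplanes $\Gamma(S)=0$ for $|S|\geq2$.

\begin{proposition}\label{prop:quadric}
If $\Gamma$ is a very general point of the quadric $u(E(S))=0$, then $\Eq_\Gamma$
is finite.
\end{proposition}

\begin{proof}
Such a $\Gamma$ is non-neutral. For a proper balanced pair, the nonzero polynomial
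$\varepsilon_{F|G}\cdot u$ vanishes on the quadric, so
$\varepsilon_{F|G}=\pm\e_{E(S)}$. If $\Eq_\Gamma$ is infinite, then
Theorem~\ref{thm:pairs} provides a balanced pair with the negative sign. The
elements of $S$ then lie in distinct rows and distinct columns. An element outside
$S$ would share a row or a column with each of them, which is impossible since
$|S|\geq3$. Hence $S=[n]$ and $F=G=\varnothing$. But then $V_{F|G}=0$, contrary to
the second condition of Definition~\ref{def:balanced}.
\end{proof}

On the hyperplanes the projections $\pi_F$ need not exist, and we argue directly.

\begin{lemma}\label{lem:triangle}
Let $z,w\in K^n$. If $\val(z_ew_e)=0$ for all $e\in E(S)$, then $\val z_e$ is
constant on $E(S)$.
\end{lemma}

\begin{proof}
On each triangle in $S$, the least value of $\val z_e$ is attained at least twice.
So is the least value of $\val w_e=-\val z_e$. Hence the three values agree.
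\end{proof}

\begin{proposition}\label{prop:neutral}
If $\Gamma$ is a very general point of the hyperplane $\Gamma(S)=0$, then
$\Eq_\Gamma$ is finite.
\end{proposition}

\begin{proof}
Otherwise, let $C$ be a curve as in Section \ref{ss:curve}. By
\eqref{eq:pairing} and \eqref{eq:virial}, on $C$ we have
\[
\sum_eu_e\,d\log(z_ew_e)=\ip{dz}{w}+\ip{z}{dw}=d\ip zw=0 .
\]
Fix a point of $C$ and take residues. The integer polynomial
$\sum_e\val(z_ew_e)\,u_e$ vanishes at $\Gamma$, so it is $\Gamma(S)$ times a linear
form. It contains no squares of variables, so the linear form is
$\sum_{l\notin S}h_l\Gamma_l$ for some numbers $h_l$. In other words,
\[
\val(z_ew_e)=
\begin{cases}
h_l&\text{if $e$ joins an element of $S$ to $l\notin S$,}\\
0&\text{otherwise.}
\end{cases}
\]

We claim that $h_l\leq0$ for every $l\notin S$. Suppose that $h_l>0$. By Lemma
\ref{lem:triangle}, after multiplying $z$ and $w$ by inverse powers of $t$, we may
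assume that $\val z_e=\val w_e=0$ on $E(S)$. For each $k\in S$, either
$\val z_{kl}>0$ or $\val w_{kl}>0$, and each alternative holds for at most one
$k$. Thus, after relabeling, $S=\{1,2\}$ and
\[
\val z_{1l}>0,\qquad \val w_{2l}>0,\qquad \val w_{1l}=0 .
\]
Suppose that $\val z_{1j}>0$ for some $j\notin\{1,2,l\}$. Then $\val z_{2j}=0$, and
hence $\val w_{1j}<h_j=\val w_{2j}$. Since $\val w_{12}=0$, this forces
$\val w_{2j}>0$. But then both $z_{jl}$ and $w_{jl}$ have positive valuation, which
is impossible. So $\val z_{1j}=\val z_{lj}\leq0$ for all $j\notin\{1,l\}$, and
\eqref{eq:vortex} gives
\[
w_1-w_l=\frac{\Gamma_1+\Gamma_l}{z_1-z_l}+(\text{terms of nonnegative valuation}).
\]
As $\Gamma_1+\Gamma_l\neq0$, this contradicts $\val w_{1l}=0$ and proves the claim.

The functions $z_ew_e$ therefore have no zeros on $C$, so they are constant. By
Lemma \ref{lem:triangle}, the functions $z_e=z_e/z_{12}$ have no zeros or poles.
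They are all constant, a contradiction.
\end{proof}

\subsection{Close edges and far edges}

For a small number of vortices, the dependence in Theorem \ref{thm:pairs} can be
excluded by counting edges.

\begin{proposition}\label{prop:count}
If $\Gamma$ is positive and $n\leq6$, then every proper balanced pair has more far
edges than close edges.
\end{proposition}

\begin{proof}
Since $\varepsilon_{F|G}\neq0$ and $\varepsilon_{F|G}\cdot u=0$, there is a far
edge. So the vectors $x$ and $y$ of Definition \ref{def:balanced}(2) are nonzero.
We show that there are at least four cells and at least $n-2$ far edges.

\smallskip
\noindent\emph{Case 1.} The supports $A$ of $x$ and $B$ of $y$ are disjoint.

Since $\ip x\one=0$, the vector $x$ takes at least two values on $A$. Likewise $y$
takes at least two values on $B$. This gives four cells. Every edge between $A$
and $B$ is far, so there are at least $4\geq n-2$ far edges.

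\smallskip
\noindent\emph{Case 2.} The supports of $x$ and $y$ meet.

The matrix $(x_RT_{RS}\,y_S)$ is nonzero, and its row sums and column sums vanish.
Its support, viewed as a bipartite graph on the rows and columns, therefore
contains a cycle of $2m\geq4$ cells. Choose one element from each of these cells.
The chosen elements span $m(2m-3)\geq2m-2$ far edges. A row and a column together
contain at most four cells of the cycle, and at most three when $m=2$. Hence each
of the other $n-2m$ elements is joined to a chosen element by a far edge.

\smallskip
With at least four cells, we have $n\geq4$ and at most $\binom{n-3}{2}$ close
edges. This is less than $n-2$ for $n=4,5,6$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
The set of $\Gamma$ for which $\Eq_\Gamma$ is infinite is constructible. If its
closure had codimension at most one, it would contain a dense open subset of an
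irreducible hypersurface $Y$, and so a very general point $\Gamma$ of $Y$. If
$\Gamma$ is regular, Theorem \ref{thm:pairs} gives a resonant pair, contrary to
Proposition \ref{prop:resonance}. If $\Gamma$ is not regular, then $Y$ is one of
the hypersurfaces excluded by Propositions \ref{prop:quadric} and
\ref{prop:neutral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
By Proposition \ref{prop:count}, the coordinates of $\varepsilon_{F|G}$ have
negative sum for every proper balanced pair. No nonempty list of such vectors sums
to zero, so $\Eq_\Gamma$ is finite by Theorem \ref{thm:pairs}.
\end{proof}

\begin{remark}\label{rem:eight}
For eight vortices of circulation $1$, the pairs with table
$\left(\begin{smallmatrix}3&3\\1&1\end{smallmatrix}\right)$ are balanced and
resonant. Each has six close edges and six far edges, so by symmetry their vectors
$\varepsilon_{F|G}$ sum to zero. A proof of Conjecture \ref{conj}(2) for all $n$
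will therefore need more information about a formal solution than its flag.
\end{remark}

\end{document}
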